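# Tensor powers and lower bounds for matrix factorizations in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buchweitz, Greuel and Schreyer conjectured that the size of a nontrivial matrix factorization is exponential in the codimension $n$ of the singular locus. The known general lower bound is linear. In characteristic $p>0$ we prove the lower bound $\frac12\exp\sqrt{n/(8p)}$ for every hypersurface and every nontrivial factorization. We prove exponential lower bounds for all nontrivial factorizations of polynomials of bounded degree, and for linear factorizations of forms of arbitrary degree. It follows that the permanent has exponential Ulrich complexity in every odd characteristic.

## 1. Introduction

Let $(Q,\mathfrak m)$ be a regular local ring and $0\ne f\in\mathfrak m^2$. A *matrix factorization* of $f$ of *size* $s$ is a pair of $s\times s$ matrices over $Q$ with $\varphi\psi=\psi\varphi=f\cdot\mathrm{id}$. It is *trivial* if it is isomorphic to a direct sum of copies of $(1,f)$ and $(f,1)$.

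Let $n$ be the codimension in $\operatorname{Spec}Q$ of the singular locus of $Q/(f)$. For irreducible $f$ and algebraically closed residue field, Buchweitz, Greuel and Schreyer [BGS] conjectured that every nonfree maximal Cohen–Macaulay $Q/(f)$-module has rank at least $2^{\lfloor (n-3)/2\rfloor}$. For nontrivial factorizations this predicts
$$s\ \ge\ 2^{\lfloor (n-1)/2\rfloor};$$
see [BW, Conjecture 1.1].

Bläser, Eisenbud and Schreyer [BES] raised a related problem. The *Ulrich complexity* $\operatorname{uc}(f)$ of an irreducible form of degree $d$ is the least $r$ such that $f$ has a factorization of size $rd$ with $\varphi$ a matrix of linear forms. They proposed proving that it is exponential for the permanent.

### Previous results

To my knowledge, the best previous results are the following.

* For arbitrary hypersurfaces the bound is linear. By Bruns [Br], the rank is at least $(n-2)/2$, so $s\ge n-2$. No superpolynomial bound was known even for all smooth cubic forms.
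* The conjecture holds for quadrics [Kn]. Erman [Er] proved it for generic forms of given degree and strength, in sufficiently many variables. Ravindra and Tripathi proved homogeneous cases of low rank; see [Er, §1].
* For Ulrich bundles on smooth complex hypersurfaces, Lopez, Raychaudhury and Takahashi [LRT] proved a linear bound. Dhillon, Ramanathan and Visscher [DRV] proved that in characteristic zero the rank of an Ulrich bundle is divisible by $\prod_{\ell\mid d}\ell^{\lfloor a/(\ell-1)\rfloor}$, where $\ell$ runs over primes and $a=\lfloor(n-3)/2\rfloor$. This is the conjectured bound for Ulrich bundles when $d$ is even. It gives nothing when all prime factors of $d$ exceed $n/2$.
* Xie [X] proved that the singular locus of the $m\times m$ permanent has codimension $2m$ in characteristic different from $2$. With [DRV], this solves the problem of [BES] for even $m$ in characteristic zero. It gives no bound for prime $m$.

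### New results

**Theorem A.** *Let $Q$ be a regular local ring of characteristic $p>0$, and let $f$ and $n$ be as above. Every nontrivial matrix factorization of $f$, of size $s$, satisfies*
$$2s\ \ge\ \exp\sqrt{\frac{n}{8p}}.$$

In the next two theorems, $k$ is algebraically closed of characteristic $p>0$ and $0\neq f\in k[x_1,\dots,x_N]$. We assume that $V(f,\partial f/\partial x_1,\dots,\partial f/\partial x_N)$ has codimension at least $n$ in $\mathbb A^N$.

**Theorem B.** *If $\deg f\le d$, then every nontrivial matrix factorization of $f$ over $k[[x_1,\dots,x_N]]$, of size $s$, satisfies*
$$2s\ \ge\ 2^{\,n/(2pd)}.$$

An isolated singularity in $n$ variables has a Koszul factorization of size $2^{n-1}$. So for fixed $p$ and $d$, its least nontrivial factorization has size $2^{\Theta(n)}$, the order of growth predicted in [BGS].

A maximal Cohen–Macaulay module of rank $r$ over a hypersurface of multiplicity $d$ has at most $rd$ generators. Hence, on a smooth hypersurface of degree $d$ in $\mathbb P^{n-1}_k$, every arithmetically Cohen–Macaulay bundle of rank less than $2^{n/(2pd)}/(2d)$ is a direct sum of line bundles.

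**Theorem C.** *Let $f$ be homogeneous of any degree $d\geq2$, and let $n\ge3$. If $(\varphi,\psi)$ is a factorization of $f$ of size $s\geq 1$ with $\varphi$ linear, then for every power $q$ of $p$,*
$$2s\ \ge\ (q/\pi)^{\,n/(2q)}.$$

The base of this exponential is independent of $d$. Taking $d=m$ and $n=2m$, by Xie's theorem, we obtain the following.

**Corollary D.** *Over any field of odd characteristic $p$, and for every $m\ge2$,*
$$\operatorname{uc}(\operatorname{per}_m)\ \ge\ \frac{1}{2m}\,(q/\pi)^{m/q},$$
*where $q=9$ if $p=3$ and $q=p$ otherwise.*

This settles the problem of [BES] for the permanent in every odd characteristic. In characteristic $2$ the permanent is the determinant.

We do not prove the full conjecture of [BGS]. Our exponents are smaller than the conjectured one, and the method does not apply in characteristic zero.

### Method

The tensor product of factorizations of $f$ and $g$ is a factorization of $f+g$ [Kn, Y]. Sheng and Tribone [ST] use iterated tensor products of $d$-fold factorizations to construct modules. We use iterated tensor products to obstruct small modules.

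From a factorization $X$ we form the factorization $A=X\otimes X^\vee$ of zero, and we estimate the homology of $A^{\otimes q}$ in two ways. Section 3 shows that its length grows at least like $q^n$. That section adapts to all primes the argument by which VandeBogert [V] proved the generalized total rank conjecture in characteristic $2$.

The matching upper bound in [V] requires a free flag, which $A$ need not have. Indeed, the conclusion of [V] fails without a flag. The cross-product matrix of $x=(x_1,x_2,x_3)^T$ and the matrix $xx^T$ form a $2$-periodic complex of rank $6<2^3$ with nonzero homology of finite length.

The main new step is Section 4, which needs no flag. It bounds homology from above and from below by the same volume, defined on a blow-up. This volume cancels when the two bounds are compared.

## 2. Preliminaries

Unless stated otherwise, complexes are $\mathbb Z/2$-graded, chain maps are even, and tensor products carry Koszul signs. We write $H(F)$ for total homology and $h(F)$ for its length. We use two standard facts.

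**(F1)** Let $Q$ be a regular local ring containing a field $k$. An acyclic finite free complex over $Q$ is isomorphic to $Q\otimes_kC$, where $C$ is a direct sum of complexes $k\xrightarrow{1}k$. Indeed, its modules of cycles are arbitrarily high syzygies, hence free.

Consequently, quasi-isomorphisms between finite free complexes are homotopy equivalences. Also, if $F$ and $G$ are finite free and $h(F)<\infty$, then $h(F\otimes G)<\infty$.

**(F2)** Let $Q$ be regular local of dimension $n$ and characteristic $p$. For a power $t$ of $p$, let $M^{[t]}$ denote the base change of $M$ along $a\mapsto a^t$. This functor raises matrix entries to the $t$-th power. It is exact [Ku], and it multiplies finite lengths by $t^n$.

We regard a factorization as a graded free module $X$ of rank $2s$ with an odd endomorphism $D$ such that $D^2=f$. Then
$$A=X\otimes X^\vee=\operatorname{End}(X),\qquad \partial a=Da-(-1)^{|a|}aD,$$
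is a differential graded (dg) algebra, free of rank $4s^2$.

Over a local ring, $X$ is the direct sum of a trivial factorization and one whose entries lie in the maximal ideal [Ei]. If $X$ is trivial, then $1\in A$ is a boundary, so $H(A)=0$. If $X$ is nontrivial, then $A/\mathfrak mA=\operatorname{End}(X/\mathfrak mX)$ is not acyclic, so $H(A)\neq0$ by (F1).

In Propositions 1 and 2, $Q=k[[x_1,\dots,x_n]]$, where $n\geq1$ and $k$ is algebraically closed of characteristic $p$.

## 3. Tensor powers have large homology

**Proposition 1.** *If $F$ is a finite free complex with $h(F)<\infty$, then*
$$h(F^{\otimes q})\ \ge\ q^n\,h(F)$$
*for every power $q$ of $p$.*

*Proof.* By iteration it suffices to treat $q=p$.

Let $C$ be a complex with an automorphism $\sigma$ such that $\sigma^p=1$. Put $\tau=\sigma-1$, so that $\tau^p=0$. Thus $(\tau,\dots,\tau)$ is a $p$-fold factorization of zero, which we group as $(\tau,\tau^{p-1})$. For a scalar $b$, define a complex $T_b(C)=Ce_0\oplus Ce_1$, with $e_i$ of parity $i$ and differential
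$$ce_0\mapsto(\partial c)e_0+b(\tau c)e_1,\qquad ce_1\mapsto-(\partial c)e_1+b(\tau^{p-1}c)e_0 .$$
The functor $T_b$ is exact, and it has two further properties.

(i) If $C$ has a contracting homotopy $\theta$ commuting with $\sigma$, then $\theta\oplus(-\theta)$ contracts $T_b(C)$.

(ii) If $b\in k^\times$ and $C=k[\sigma]/(\sigma^p-1)\otimes_kC'$, then $T_b(C)$ is acyclic. Indeed, it is the tensor product of an acyclic complex of vector spaces with $C'$.

Let $\sigma$ act on $F^{\otimes p}$ by cyclic permutation. Fix $b\in k^\times$, and consider the functor
$$\mathcal T(F)=H\bigl(T_b(F^{\otimes p})\bigr)$$
on all finite free complexes. We first show that $\mathcal T(F)\cong (H(F)^{[p]})^{\oplus2}$.

*Step 1: if $F$ is acyclic, then $\mathcal T(F)=0$.* Write $F=Q\otimes_kC$ as in (F1), and lift the grading of $C$ to a $\mathbb Z$-grading. Then $C^{\otimes p}$ is a bounded acyclic complex of $k[\sigma]$-modules. Its canonical truncations give a finite $\sigma$-stable filtration whose quotients are cones of identity maps. Now apply (i).

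This argument also works over any localization of $Q$ at a prime, and with $b$ an indeterminate.

*Step 2: a short exact sequence $0\to F'\to F\to F''\to0$ of finite free complexes gives a periodic exact sequence*
$$\cdots\to\mathcal T(F')\to\mathcal T(F)\to\mathcal T(F'')\to\mathcal T(F')\to\cdots.$$
Filter $F^{\otimes p}$ by the number of factors lying in $F'$. The two extreme quotients are $F'^{\otimes p}$ and $F''^{\otimes p}$. Each other quotient is a direct sum indexed by the $j$-element subsets of $\mathbb Z/p$, where $0<j<p$. The cyclic group permutes these subsets freely, so (ii) applies to those quotients. This gives the exact sequence.

In particular, $\mathcal T$ preserves finite direct sums, so it is additive. A null-homotopic map factors through an acyclic finite free complex. By Step 1, homotopic maps therefore induce the same map on $\mathcal T$.

*Step 3: if $P$ has zero differential, then $\mathcal T(P)\cong(P^{[p]})^{\oplus2}$, naturally in $P$.* Choose a homogeneous basis $\{u\}$ of $P$. The tensors $u^{\otimes p}$ are fixed by $\sigma$, since $(-1)^{p-1}=1$ in $k$. The other basis tensors span a free $Q[\sigma]/(\sigma^p-1)$-module. Hence both $\ker\tau/\operatorname{im}\tau^{p-1}$ and $\ker\tau^{p-1}/\operatorname{im}\tau$ are free on the classes of the $u^{\otimes p}$.

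For a homogeneous element $\sum a_uu$, the class of $(\sum a_uu)^{\otimes p}$ in either quotient is $\sum a_u^pu^{\otimes p}$. This proves naturality.

*Step 4: the general case.* Choose a graded free presentation $P_1\to P_0\to H(F)\to0$. Give each $P_i$ the zero differential, and lift to a chain map $P_0\to F$. The composite $P_1\to F$ is null-homotopic, so Steps 2 and 3 give a map
$$\eta_F:(H(F)^{[p]})^{\oplus2}\to\mathcal T(F).$$
Two chain maps out of $P_0$ that agree on homology are homotopic. Hence $\eta_F$ is independent of the choices and natural in $F$.

We show that $\eta_F$ is an isomorphism by induction on the projective dimension of $H(F)$. If $H(F)$ is free, then $F$ is homotopy equivalent to $H(F)$, and Step 3 applies.

Otherwise, extend $P_0\to F$ to a surjection $P=P_0\oplus E\to F$, with $E$ finite free and acyclic. Its kernel $F'$ is finite free, and
$$0\to H(F')\to H(P)\to H(F)\to0$$
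is exact. By induction, $\eta_{F'}$ and $\eta_P$ are isomorphisms. By (F2), the map $\mathcal T(F')\to\mathcal T(P)$ is then injective. By Step 2 its cokernel is $\mathcal T(F)$, so $\eta_F$ is an isomorphism.

If $h(F)<\infty$, we conclude that
$$h\bigl(T_b(F^{\otimes p})\bigr)=2p^nh(F)\qquad\text{for all } b\in k^\times. \tag{1}$$

*Step 5: specialization to $b=0$.* Let $\beta$ be an indeterminate, and put
$$M=H\bigl(T_\beta(F^{\otimes p}\otimes_QQ[\beta])\bigr).$$
This is a finitely generated $Q[\beta]$-module. By Step 1 it vanishes at every nonmaximal prime of $Q$. So it is killed by a power of $\mathfrak m$, and is finitely generated over $k[\beta]$.

For each $b\in k$ there is an exact sequence
$$0\to M/(\beta-b)M\to H\bigl(T_b(F^{\otimes p})\bigr)\to(0:_M\beta-b)\to0 .$$
For general $b$, equation (1) shows that $M$ has rank $2p^nh(F)$ over $k[\beta]$. For $b=0$, the middle term has dimension $2h(F^{\otimes p})$, and this is at least the rank of $M$. ∎

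## 4. Two bounds in terms of one volume

We use two published results.

**(S)** If $Q$ is a regular ring of characteristic $p$ and $Y\to\operatorname{Spec}Q$ is proper and surjective, then $Q\to R\Gamma(Y,\mathcal O_Y)$ has a left inverse in the derived category of $Q$. This combines [Ho] and [Bh, Theorem 1.4].

**(L)** Let $Q$ be regular local of dimension $n$. If $\mathfrak a_1,\mathfrak a_2,\dots$ are $\mathfrak m$-primary ideals with $\mathfrak a_i\mathfrak a_j\subseteq\mathfrak a_{i+j}$, then $\operatorname{length}(Q/\mathfrak a_j)/j^n$ has a finite limit [C, Theorem 1.1].

**Proposition 2.** *Let $A$ be a unital dg $Q$-algebra, free of finite rank $R$, with $0<h(A)<\infty$. There is a real number $v>0$ such that*

(a) $h(A^{\otimes q})\le R^q\,v\,n^n$ *for every integer $q\ge1$;*

(b) $h(A)\ge v\left(u^n-\frac R2(u-1)^n\right)$ *for every real number $u\ge1$.*

The proof of (a) is in the spirit of the blow-up proof of the Briançon–Skoda theorem [LT]. The count in (b) is modelled on lower bounds for Hilbert–Kunz multiplicities [Ha, WY].

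*Proof.* The complex $A$ is acyclic over the fraction field of $Q$. So $A_0$ and $A_1$ both have rank $R/2$, and $1$ is a boundary over the fraction field. Also, $1$ is part of a basis of $A_0$, since $A/\mathfrak mA\neq0$.

*Definition of $v$.* Choose bases, and let $\rho$ be the rank of the matrix $\partial:A_1\to A_0$. Let $I$ be its ideal of $\rho\times\rho$ minors. Let $I'\supseteq I$ be the ideal of $\rho\times\rho$ minors of the augmented matrix $(\partial\mid1)$, whose last column is the element $1\in A_0$. By (F1), $A$ is split exact at every nonmaximal prime. So $I$ contains a power of $\mathfrak m$.

Let $Y$ be the blow-up of $\operatorname{Spec}Q$ along $II'$. It is integral, and its fibres over $\operatorname{Spec}Q$ have dimension at most $n-1$. Both $I\mathcal O_Y$ and $I'\mathcal O_Y$ are invertible. Put
$$\mathcal L=I\mathcal O_Y\cdot(I'\mathcal O_Y)^{-1}\subseteq\mathcal O_Y,$$
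and for integers $j\geq 0$ put
$$\mathfrak a_j=\{g\in Q: g\mathcal O_Y\subseteq\mathcal L^j\},\qquad\lambda(j)=\operatorname{length}(Q/\mathfrak a_j).$$
Then $I^j\subseteq\mathfrak a_j$ and $\mathfrak a_i\mathfrak a_j\subseteq\mathfrak a_{i+j}$. If $\mathcal L=\mathcal O_Y$, then $\lambda=0$. Otherwise (L) applies. In either case the limit
$$v=\lim_{j\to\infty}\lambda(j)/j^n$$
exists. Its positivity will follow from (a) with $q=1$.

Fix a power $t$ of $p$, and let $B=A^{[t]}$. The corresponding ideals of minors $I_B$ and $I'_B$ are generated by the $t$-th powers of the minors for $A$. Therefore
$$I_B\mathcal O_Y\cdot(I_B'\mathcal O_Y)^{-1}=\mathcal L^t. \tag{2}$$

*Proof of (a).* Near any point of $Y$, the ideal $I_B\mathcal O_Y$ is generated by one minor $\Delta$, and $I'_B\mathcal O_Y$ by one minor $\Delta'$. Let $c_1,\dots,c_\rho\in\partial B_1$ be the columns used in $\Delta$. Over the fraction field they span the image of $\partial$, which contains $1$. Cramer's rule gives
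$$\Delta\cdot1=\sum_i\Delta_ic_i\qquad\text{with }\Delta_i\in I'_B.$$
Dividing by $\Delta'$, we see that the local generator $g=\Delta/\Delta'$ of $\mathcal L^t$ satisfies $g\cdot1=\partial a$ for a local section $a$ of $\mathcal O_Y\otimes B_1$.

Let $G=B^{\otimes q}$, which is a dg $B$-module through its first factor. For a local cycle $z$ of $\mathcal O_Y\otimes G$ we have $gz=\partial(az)$. So each inclusion
$$\mathcal L^{(j+1)t}\otimes G\longrightarrow\mathcal L^{jt}\otimes G \tag{3}$$
induces zero on homology sheaves.

Regard these as $2$-periodic $\mathbb Z$-graded complexes, and compute their hypercohomology with a finite affine cover of $Y$. The resulting spectral sequences converge. Their $E_2$-terms are the groups $H^i(Y,\mathcal H)$, where $\mathcal H$ is a homology sheaf. These vanish unless $0\le i\le n-1$, by the bound on fibre dimension.

Each map (3) is zero on $E_2$, so it raises the induced filtration on hypercohomology by at least one. A composite of $n$ such maps is zero. Thus
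$$\mathbb H(Y,\mathcal L^{nt}\otimes G)\to\mathbb H(Y,\mathcal O_Y\otimes G)\quad\text{is zero.} \tag{4}$$

On the other hand, $H(G)\to\mathbb H(Y,\mathcal O_Y\otimes G)$ is injective by (S). Here we use that $G$ is termwise free, so that tensoring with $G$ preserves quasi-isomorphisms between bounded complexes.

A cycle of $G$ lying in $\mathfrak a_{nt}G$ defines a class in the source of (4). By the injectivity just noted, it is a boundary in $G$. Hence, if $Z$ is the module of cycles of $G$, then $H(G)$ is a quotient of
$$Z/(Z\cap\mathfrak a_{nt}G)\ \subseteq\ G/\mathfrak a_{nt}G.$$
Since $G=(A^{\otimes q})^{[t]}$, fact (F2) gives
$$t^n\,h(A^{\otimes q})=h(G)\le R^q\lambda(nt).$$
Divide by $t^n$ and let $t\to\infty$ to obtain (a).

*Proof of (b).* Let $P=\{a\in B_1:\partial a\in Q\cdot1\}$. Define $\gamma:P\to Q$ by $\partial a=\gamma(a)\cdot1$, and put $J=\gamma(P)$. The class of $1$ generates a copy of $Q/J$ in $H(B)$. We claim that
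$$\gamma(P\cap\mathfrak a_jB_1)\subseteq\mathfrak a_{j+t}\qquad\text{for all }j\ge0. \tag{5}$$

Let $a\in P\cap\mathfrak a_jB_1$ and $g=\gamma(a)$. The column $g\cdot1$ is a linear combination of the columns of $\partial$ with coefficients in $\mathfrak a_j$. So multiplying by $g$ sends any $\rho\times\rho$ minor of $(\partial\mid1)$ that uses the last column into $\mathfrak a_jI_B$. The same holds for the other minors, because $1$ is a basis element and hence $g\in\mathfrak a_j$. Thus $gI'_B\subseteq\mathfrak a_jI_B$. By (2), $g\mathcal O_Y\subseteq\mathcal L^{j+t}$, which proves (5).

By (5), the module $(J+\mathfrak a_{j+t})/\mathfrak a_{j+t}$ is a quotient of
$$P/(P\cap\mathfrak a_jB_1)\ \subseteq\ B_1/\mathfrak a_jB_1.$$
Its length is therefore at most $\frac R2\lambda(j)$. It follows that
$$t^nh(A)=h(B)\ \ge\ \operatorname{length}Q/(J+\mathfrak a_{j+t})\ \ge\ \lambda(j+t)-\tfrac R2\lambda(j).$$
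Take $j=\lfloor(u-1)t\rfloor$, divide by $t^n$, and let $t\to\infty$ to obtain (b). ∎

### Proof of Theorem A

Let $X$ be a nontrivial factorization of size $s$. Put $A=\operatorname{End}(X)$, $R=4s^2$ and $L=\ln R$. Then $H(A)\ne0$ and $L\geq\ln4$.

If a prime $\mathfrak p$ lies outside the singular locus, then $f\notin\mathfrak p^2Q_{\mathfrak p}$. In that case $X_{\mathfrak p}$ is trivial and $H(A)_{\mathfrak p}=0$. So a minimal prime of the support of $H(A)$ has height at least $n$.

Localize at such a prime, complete, and extend the coefficient field to its algebraic closure. This preserves $R$ and gives a power series ring of dimension at least $n$. Increasing $n$ if necessary, we may therefore assume that $Q=k[[x_1,\dots,x_n]]$ with $k$ algebraically closed, and that $0<h(A)<\infty$.

Since $L=2\ln(2s)$, we must show that $L^2\ge n/(2p)$. This is clear if $L>n$, so assume $L\le n$.

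Apply Proposition 2(b) with $u=n/L$. Since $(1-1/u)^n\le e^{-L}=1/R$, we get
$$h(A)\ge\tfrac12\,v\,(n/L)^n .$$
For every power $q$ of $p$, Propositions 1 and 2(a) now give
$$\tfrac12\,q^n\,v\,(n/L)^n\ \le\ q^nh(A)\ \le\ h(A^{\otimes q})\ \le\ R^q\,v\,n^n .$$
Cancelling $vn^n$ yields
$$(q/L)^n\le 2R^q. \tag{6}$$

Choose $q$ so that $y=q/L$ lies in $[e,pe)$. Take logarithms in (6) and divide by $y$. Since $(\ln y)/y$ is decreasing for $y\geq e$,
$$L^2+\frac{\ln2}{y}\ \ge\ n\,\frac{\ln y}{y}\ \ge\ n\,\frac{1+\ln p}{ep}\ \ge\ \frac{3n}{5p}.$$
Finally, $(\ln2)/y\le(\ln 2)/e\le L^2/5$, because $L\geq\ln 4$. Hence $L^2\ge n/(2p)$. ∎

## 5. Exponential bounds

Let $f\in k[x_1,\dots,x_N]$ have degree at most $d$. Suppose that $\Sigma=V(f,\partial f/\partial x_1,\dots,\partial f/\partial x_N)$ has codimension at least $n$. Let $(X,D)$ be a nontrivial factorization of $f$ over $k[[x_1,\dots,x_N]]$, of size $s$.

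Differentiating $D^2=f$ shows that $(\partial f/\partial x_i)\cdot1$ is the boundary of $\partial D/\partial x_i$ in $\operatorname{End}(X)$. Also, $f\cdot1$ is the boundary of the map that equals $D$ on $X_1$ and zero on $X_0$.

Choose a linear subspace $W\subseteq\mathbb A^N$ of dimension $n$ such that the origin is isolated in $W\cap\Sigma$. Let $Q$ be the completed local ring of $W$ at the origin, and let $A=\operatorname{End}(X)\otimes Q$. The fibre at the origin is unchanged by this restriction, so $H(A)\neq0$.

**Lemma 3.** *The length $h(A)$ is finite, and for every power $q$ of $p$,*
$$(2s)^{2q}\ \ge\ (2q/d)^n\,h(A).$$

*Proof.* The restrictions to $W$ of $f$ and its $N$ partial derivatives generate an $\mathfrak m$-primary ideal of $Q$. This ideal kills $H(A)$, so $h(A)<\infty$.

Choose $n$ general linear combinations $g_1,\dots,g_n$ of these polynomials. They form a regular sequence in $Q$. Bézout's inequality for an isolated intersection point [F, §12.3] gives
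$$\operatorname{length}Q/(g_1,\dots,g_n)\le d^n.$$

Multiplication by each $g_i$ is null-homotopic on $G=A^{\otimes q}$, and hence on every quotient $G/(g_1,\dots,g_j)G$. By the long exact sequence, each successive reduction modulo $g_i$ doubles the length of homology. Therefore
$$2^nh(G)=h\bigl(G/(g_1,\dots,g_n)G\bigr)\le(2s)^{2q}d^n .$$
Proposition 1 gives $h(G)\ge q^nh(A)$, and the lemma follows. ∎

### Proof of Theorem B

Choose a power $q$ of $p$ with $d\le q<pd$. Since $h(A)\geq1$, Lemma 3 gives $(2s)^{2q}\ge2^n$. Hence $2s\ge2^{n/(2pd)}$. ∎

### Proof of Theorem C

Since $n\ge3$, the form $f$ is irreducible. So $\det\varphi$ is a scalar multiple of a positive power of $f$, and $s\ge d$. The entries of $\psi=f\varphi^{-1}$ are forms of degree $d-1$. In particular, the factorization is nontrivial at the origin.

The algebra $A$ above is now the completion of a graded complex $A'$ over the polynomial ring $k[W]$. As $\Sigma$ is a cone, $W\cap\Sigma=\{0\}$. Thus $H(A')$ has finite dimension $h(A)$.

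Give the variables degree $2$. Place the generators of the target of $\varphi$ in degree $0$, and those of its source in degree $2-d$. Then $D$ and $\partial$ are homogeneous of degree $d$. Taking Hilbert series gives
$$\frac{s^2(1+z^{2-d})(1+z^{d-2})}{(1-z^2)^n}=\operatorname{Hilb}_{H(A')}(z)+(1+z^{-d})\operatorname{Hilb}_{\operatorname{im}\partial}(z).$$
The last series is a Laurent polynomial divided by $(1-z^2)^n$. We may therefore evaluate at $z=e^{\pi i/d}$, where $1+z^{-d}=0$. This yields
$$h(A)\ \ge\ \bigl|\operatorname{Hilb}_{H(A')}(e^{\pi i/d})\bigr|=s^2\Bigl(2\sin\frac\pi d\Bigr)^{2-n}\ \ge\ s^2\Bigl(\frac d{2\pi}\Bigr)^{n-2}\ \ge\ \Bigl(\frac d{2\pi}\Bigr)^n .$$
Substituting in Lemma 3 cancels the degree:
$$(2s)^{2q}\ge(q/\pi)^n.$$
This proves Theorem C. Corollary D follows, since extending the ground field cannot increase Ulrich complexity. ∎
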